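\documentclass[11pt]{article}
\usepackage{a4}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\title{A note on static anti-de Sitter vacua in five dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\providecommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Lap}{\Delta}
\newcommand{\D}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newtheoremstyle{break}{12pt}{16pt}{\itshape}{}{\bfseries}{}{\newline}%
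  {\thmname{#1}\thmnumber{ #2}\thmnote{ \normalfont{(#3)}}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{break}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Anderson, Chru\'sciel and Delay constructed five-dimensional static vacuum spacetimes with negative cosmological constant whose conformal boundary is a small perturbation of the round cylinder $\RR\times S^3$.
We remove the smallness assumption: every static conformal structure of positive type on $\RR\times S^3$ bounds such a spacetime, geodesically complete and without horizon.
This rests on a compactness theorem that assumes nothing about the topology or the curvature of the interior.
Following Haslhofer-M\"uller, we obtain it by applying the Cheeger-Naber estimate to a conformal rescaling of the time slices.
\end{abstract}

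\section{Introduction}

We solve the Dirichlet problem at infinity for the static vacuum Einstein equations with negative cosmological constant in $4+1$ dimensions, for all boundary data of positive type on the three-sphere.

Let $Z$ be the interior of a compact connected $4$-manifold $\bar Z$ with connected boundary $N$. A \emph{static vacuum} on $Z$ consists of a metric $q$ and a function $V>0$ such that
\begin{equation}\label{static}
\Rc_q=V^{-1}\Hess_q V-4q,\qquad \Lap_q V=4V.
\end{equation}
These equations say that the Lorentz metric $-V^2dt^2+q$ on $\RR\times Z$, or equivalently the Riemannian metric
\begin{equation}\label{warped}
g=V^2d\theta^2+q\quad\text{on}\quad X=S^1\times Z,
\end{equation}
is Einstein with constant $-4$. We say that $(Z,q,V)$ \emph{fills} a smooth metric $k$ on $N$ if, for a defining function $x$ of the boundary, $x^2g$ extends to a $C^2$ metric on $S^1\times\bar Z$ whose restriction to $S^1\times N$ is conformal to $d\theta^2+k$. The conformal boundary of the spacetime is then $-dt^2+k$, and every static conformal structure can be written in this form. For example, anti-de Sitter space fills the round metric $k_0$ on $S^3$.

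Which metrics can be filled? In the AdS/CFT correspondence a filling is a candidate for the ground state of a field theory on the space $(N,k)$, and $4+1$ is the dimension of the basic example. The natural hypothesis, compare Witten-Yau \cite{WY99}, is the positivity of the lowest eigenvalue
\begin{equation}\label{positive}
\lambda(k):=\lambda_1(-6\Lap_k+R_k)>0.
\end{equation}
It says that $d\theta^2+k$ has positive Yamabe constant, and it holds whenever $R_k>0$.

In $3+1$ dimensions, Anderson-Chru\'sciel-Delay \cite{ACD02} solved this problem for large data on $S^2$, by means of Anderson's degree theory for Poincar\'e-Einstein $4$-manifolds \cite{And08}. In higher dimensions they used Lee's implicit function theorem \cite{Lee06} to perturb known nondegenerate solutions \cite{ACD05}. On $S^3$ this gives a filling under the assumption
\begin{equation}\label{small}
\|k-k_0\|_{C^{2,\alpha}}<\eps .
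\end{equation}
To our knowledge, all previously known fillings in $4+1$ dimensions come from perturbation or gluing arguments, or from imposing further symmetry. We show that \eqref{small} can be replaced by \eqref{positive}.

\begin{thm}[Existence of static vacua]\label{thm_exist}
Every smooth metric $k$ on $S^3$ with $\lambda(k)>0$ is filled by a static vacuum on the ball $B^4$. If a finite group $\Gamma$ acts freely and isometrically on $(S^3,k)$, then the filling can be chosen so that the action extends to $B^4$, preserves $q$ and $V$, and has a fixed point.
\end{thm}

The resulting spacetime has no horizon. It is geodesically complete, because $q$ is complete and $V$ is bounded below.

The obstacle to a degree theory in dimension five is compactness. For instance, B\"ohm's asymptotically conical Ricci-flat metric on $\RR^3\times S^2$ \cite{Boh99} is a potential bubble that embeds in every $5$-manifold. For static vacua we prove the following result, in which the manifolds $Z_i$ are arbitrary.

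\begin{thm}[Compactness of static vacua]\label{thm_comp}
Let $k_i\to k$ smoothly on a closed connected $3$-manifold $N$, with $\lambda(k)>0$, and let $(Z_i,q_i,V_i)$ fill $k_i$. Then the $\bar Z_i$ belong to finitely many diffeomorphism types. A subsequence converges in the pointed Gromov-Hausdorff sense to an orbifold with finitely many singular points and a continuous orbifold metric. Away from the singular points the convergence is smooth, and the limit is a static vacuum that fills $k$.
\end{thm}

\begin{rem}
One cannot allow $\lambda(k)=0$ in Theorem \ref{thm_comp}. A flat $3$-torus is filled by infinitely many AdS solitons, which degenerate to a cusp; see \cite[Sec.~1]{And08} for the analogous examples one dimension lower. We make no claim about uniqueness, or about existence when $N$ is not a spherical space form.
\end{rem}

The closest earlier work concerns Poincar\'e-Einstein $4$-manifolds. Compactness theorems on a fixed manifold, under homological assumptions, are due to Anderson \cite{And08} and, with a bound for the Weyl energy, to Chang-Ge \cite{CG25}; see \cite{CG26} for a related rigidity theorem in higher dimensions. Recently Loren \cite{Lor26} and Mazurowski-Wang-Yao-Zhou \cite{MWYZ26} used a degree modulo two to construct equivariant fillings of positive conformal classes on $S^3$, and deduced sharp bounds for Yamabe constants of space forms. Our continuation argument follows the scheme of these papers and of \cite{And08}.

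The main idea comes from the compactness theorem of Haslhofer-M\"uller for 4d Ricci shrinkers \cite{HM15}. Using an observation of Z.~Zhang \cite{Z10}, they absorb the Hessian term of the soliton equation into a conformal factor, so that the $L^2$ curvature estimate of Cheeger-Naber \cite{CN15} applies and makes topological assumptions unnecessary. The same conformal change works for \eqref{static}, with $f=-\log V$ as the potential. What has to be supplied is uniform control of the asymptotic region. For this we use the volume comparison method of Dutta-Javaheri \cite{DJ10} and Li-Qing-Shi \cite{LQS17}, together with the idea of Chang-Ge \cite{CG25} that after a blow-up at the boundary it meets the sharp Sobolev inequality.

\section{The proof of the compactness theorem}\label{sec_comp}

We will split a filling into a collar of uniform size and a core of bounded diameter. On the core we will prove that the metric $\tilde q=Vq$ satisfies
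\begin{equation}\label{toshow}
\int \abs{\widetilde{\Rm}}_{\tilde q}^2\,dV_{\tilde q}\leq C,
\end{equation}
where $C$ depends only on the boundary data.

The analysis of the collar does not use the circle symmetry. So let $(X^5,g)$ be any \emph{Poincar\'e-Einstein manifold}, i.e.\ a $C^2$ conformally compact manifold with $\Rc=-4g$. We assume that its boundary $M^4$ is connected, and let $h$ be a smooth representative of its conformal infinity. By Chru\'sciel-Delay-Lee-Skinner \cite[Thm.~A]{CDLS05} there are \emph{geodesic coordinates} $E:[T_g,\infty)\times M\to X$ near infinity in which
\begin{equation}\label{FG}
E^*g=dr^2+e^{2r}\big(h-x^2P+O(x^3)\big),\qquad x=e^{-r}.
\end{equation}
Here $P$ is the Schouten tensor of $h$, so $\tr P=R_h/6$, and the expansion may be differentiated twice. In the variable $x$, the map $E$ is a $C^1$ diffeomorphism up to the boundary, where it is the identity. These coordinates are determined by $h$. Indeed, the difference of two candidates for $r$ tends to zero at infinity and is monotone along the gradient lines of either one, so it vanishes.

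We extend $E$ to $\RR\times M$ along the geodesics $E(\cdot,y)$, and write $\Sigma_s=E(\{s\}\times M)$. We extend $r$ to a $1$-Lipschitz function on $X$ by setting $r(p)=s-d(p,\Sigma_s)$ for any large $s$. The first lemma is a pointwise version of the argument of \cite{DJ10,LQS17}.

\begin{lemma}[Distance functions at infinity]\label{lem_u}
Let $p\in X$. As $s\to\infty$, the functions $e^{s-d(p,E(s,\cdot))}$ converge uniformly to a positive Lipschitz function $u_p$ on $M$, with $\max u_p=e^{r(p)}$. It satisfies
\begin{equation}\label{subsol}
-6\Lap_h u_p+R_hu_p\leq 48u_p^3
\end{equation}
in the viscosity and the distributional sense, and for all $\rho>0$ we have
\begin{equation}\label{volratio}
\frac{6}{\pi^2}\int_M u_p^4\,dV_h\leq\frac{\Vol B_\rho(p)}{\Vol B_\rho^{\HH^5}}\leq 1.
\end{equation}
\end{lemma}

\begin{proof}
The constants in this proof may depend on $g$ and $p$. The functions $b_s=d(p,E(s,\cdot))-s$ are nonincreasing in $s$ and have minimum $-r(p)$. By \eqref{FG}, there is $T>r(p)$ such that
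\[
\Hess r\geq(1-Ce^{-2r})(g-dr^2)\geq0\quad\text{on}\quad\{r\geq T\}.
\]
Once a unit speed geodesic from $p$ has entered this set, it satisfies $\dot r\geq0$, and $\sigma=1-\dot r^2$ satisfies $\dot\sigma\leq-2(1-Ce^{-2r})\dot r\sigma$. Hence $\sigma\leq Ce^{-2r}$. By the first variation formula the $b_s$ are uniformly Lipschitz with respect to $h$. So they converge uniformly to a Lipschitz function $b$, and $u_p=e^{-b}$.

Suppose that $b$ has a strict local minimum at $y_0$. Then $b_s$ has a local minimum at points $y_s\to y_0$, and a minimizing geodesic from $p$ to $E(s,y_s)$ meets $\Sigma_s$ orthogonally. The second variation formula bounds the mean curvature of $\Sigma_s$ there:
\[
4+\tfrac16R_h(y_s)e^{-2s}+O(e^{-3s})\leq4\coth\big(s+b_s(y_s)\big).
\]
Letting $s\to\infty$ gives $R_h(y_0)\leq48u_p(y_0)^2$. Now let a smooth function $\psi>0$ touch $u_p$ strictly from above at $y_0$. Replacing $h$ by $\psi^2h$ replaces $r$ by $r-\log\psi+o(1)$, and so $u_p$ by $u_p/\psi$. Thus $R_{\psi^2h}(y_0)\leq48$, which means that $-6\Lap_h\psi+R_h\psi\leq48\psi^3$ at $y_0$. This is \eqref{subsol} in the viscosity sense. Since $u_p$ is continuous, it also holds in distributions.

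Finally, the uniform convergence of $b_s$ gives $e^{-4\rho}\Vol B_\rho(p)\to\frac14\int u_p^4$ as $\rho\to\infty$. The corresponding limit in $\HH^5$ is $\pi^2/24$, so \eqref{volratio} follows from the Bishop-Gromov inequality.
\end{proof}

We record two consequences. Evaluating \eqref{subsol} at a maximum of $u_p$, we get
\begin{equation}\label{width}
48e^{2r}\geq\min_MR_h\quad\text{on}\quad X.
\end{equation}
If the Yamabe constant $Y(M,[h])$ is positive, then testing \eqref{subsol} with $u_p$ and using $Y(S^4)=8\sqrt6\,\pi$ gives the inequality of Li-Qing-Shi,
\begin{equation}\label{LQS}
\Vol B_\rho(p)\geq\big(Y(M,[h])/Y(S^4)\big)^2\Vol B_\rho^{\HH^5}.
\end{equation}

From now on $h$ ranges over a set $\cK$ of metrics on $M$ that is compact in $C^\infty$.

\begin{lemma}[Almost hyperbolicity]\label{lem_hyp}
Let $(X_i,g_i)$ be Poincar\'e-Einstein with boundary metrics $h_i\in\cK$, and let $p_i\in X_i$ satisfy $r(p_i)\to\infty$. Then $(X_i,g_i,p_i)$ converges smoothly to $\HH^5$.
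\end{lemma}

\begin{proof}
Replace $h_i$ by $e^{2r(p_i)}h_i$. Then $u_i=u_{p_i}$ has maximum $1$, attained at some point $y_i$, and $(M,h_i,y_i)$ converges smoothly to $\RR^4$. By \eqref{subsol} and Caccioppoli's inequality, a subsequence of the $u_i$ converges weakly in $H^1_{\rm loc}$ and strongly in $L^4_{\rm loc}$. The limit $u$ satisfies $-\Lap u\leq8u^3$, and $u\in L^4(\RR^4)$ by \eqref{volratio}. Since $\Lap u_i\geq-C$ and $u_i(y_i)=1$, the mean value inequality shows that $u\not\equiv0$.

Let $\chi$ be a standard cutoff function with gradient supported in $B_{2\rho}\setminus B_\rho$. Testing with $\chi^2u$ and using the sharp Sobolev inequality, we obtain
\[
\frac{8\pi}{\sqrt6}\|\chi u\|_{L^4}^2\leq\int\abs{\D(\chi u)}^2\leq8\int u^4+C\|u\|^2_{L^4(B_{2\rho}\setminus B_\rho)}.
\]
Letting $\rho\to\infty$ gives $\int u^4\geq\pi^2/6$. So the volume ratios \eqref{volratio} at $p_i$ tend to $1$. The same holds for any points at bounded distance from $p_i$. By Anderson's $\eps$-regularity theorem \cite[Thm.~3.2]{And90} the sequence subconverges smoothly, and by the equality case of Bishop's inequality every limit is $\HH^5$.
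\end{proof}

Next we compare $g$ with the model metric
\begin{equation}\label{model}
\gamma_h=dr^2+h(J\,\cdot\,,J\,\cdot\,),\qquad J=e^rI-\tfrac12e^{-r}P,
\end{equation}
which is defined for large $r$. Since $J''=J$, all planes containing $\partial_r$ have curvature exactly $-1$. Since $\gamma_h$ agrees with the Fefferman-Graham expansion \eqref{FG} to second order, we have
\begin{equation}\label{approx}
\abs{\D^j(\Rc_{\gamma_h}+4\gamma_h)}\leq C_je^{-3r}\qquad(j\geq0).
\end{equation}
Here and below, norms and derivatives on the collar refer to $\gamma_h$.

\begin{lemma}[Uniform collar]\label{lem_collar}
There are constants $T$ and $C_j$, depending only on $\cK$, such that the following holds for every Poincar\'e-Einstein manifold with boundary metric $h\in\cK$. The map $E$ is a diffeomorphism from $(T,\infty)\times M$ onto $\{r>T\}$, and there is an embedding $\Phi:[T+1,\infty)\times M\to X$ with
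\begin{equation}\label{collar}
d(\Phi,E)\leq C_0e^{-5r/2},\qquad\abs{\D^j(\Phi^*g-\gamma_h)}\leq C_je^{-5r/2}\qquad(j\geq0).
\end{equation}
If a compact group acts on $\bar X$ preserving $g$ and $h$, then $\Phi$ can be taken equivariant.
\end{lemma}

\begin{proof}
Fix a small $\eta=\eta(\cK)>0$ and then a large $T_0=T_0(\cK,\eta)$. By Lemma \ref{lem_hyp} we may assume that $g$ has uniformly bounded geometry on $\{r\geq T_0\}$. For $T\geq T_0$ set
\[
w_T=\eta e^{-5(r-T)/2}.
\]
Let $\cE=W(\cdot,\D r)\D r$ be the radial part of the Weyl tensor, so that the radial curvature operator is $\cE-I$. Call $T\geq T_0$ \emph{admissible} if $E$ maps $(T,\infty)\times M$ diffeomorphically onto $\{r>T\}$, with $r(E(s,y))=s$, and if $\abs{\cE}\leq w_T$ on this set. By \eqref{FG} we have $\cE=O(e^{-3r})$, with a constant depending on $g$. So all large $T$ are admissible, and there is a least admissible value $T(g)$. We have to bound it.

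\smallskip
\emph{Step 1: consequences of admissibility.} Let $T$ be admissible. In a parallel frame along $E(\cdot,y)$, the shape operator of $\Sigma_s$ satisfies $S'+S^2=I-\cE$. Hence $A=e^{2s}(S-I)$ satisfies
\[
A(s)=P+\int_s^\infty\big(e^{-2\sigma}A^2+e^{2\sigma}\cE\big)\,d\sigma .
\]
Since $\abs{P}\leq\eta e^{2T}$, a continuity argument from $s=\infty$ gives $\abs{A}\leq4\eta e^{2T}$ for $s\geq T$, and then $\abs{S-I-e^{-2s}P}\leq Cw_T$. Integrating once more, we get
\begin{equation}\label{C0}
\abs{E^*g-\gamma_h}\leq Cw_T\quad\text{on}\quad[T,\infty)\times M.
\end{equation}
In particular $E$ is an immersion along $\{T\}\times M$.

It is also injective there. Otherwise two local inverses would define smooth functions $r_1,r_2$ near a point $z$, with $r_1(z)=r_2(z)=T$, such that the sets $\{r_1>T\}$ and $\{r_2>T\}$ are disjoint. But $S>0$, so a geodesic through $z$ that is orthogonal to both gradients enters both sets immediately. Therefore $E$ remains a diffeomorphism from $(T-\eps,\infty)\times M$ onto $\{r>T-\eps\}$, with $r(E(s,y))=s$, for some $\eps>0$.

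\smallskip
\emph{Step 2: smoothing.} We claim that for admissible $T$ there is an embedding $\Phi$ of $[T+1,\infty)\times M$ with
\begin{equation}\label{smoothed}
d(\Phi,E)\leq Cw_T,\qquad\abs{\D^j(\Phi^*g-\gamma_h)}\leq C_jw_T.
\end{equation}
Identify the collar with its image under $E$. Let $B$ be a $\gamma_h$-ball of small fixed radius, with $\gamma_h$-harmonic coordinates $z$, and let $w$ be the value of $w_T$ at its center. Let $\hat z$ be $g$-harmonic with the same boundary values as $z$. By \eqref{C0} and the standard estimates for equations in divergence form, $\hat z-z=O(w)$ in $H^1\cap L^\infty$. Since $g$ has bounded geometry, the $g$-covariant derivatives of $\hat z$ are bounded in the interior. The functions $g(\D\hat z^a,\D\hat z^b)$ are thus uniformly Lipschitz there, and they are $O(w)$-close in $L^2$ to the coefficients $\gamma_h^{ab}$. For small $\eta$ it follows that $\hat z$ is a chart, with uniform bounds, on a smaller ball.

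Now subtract the equations for the Ricci tensors of $g$ and $\gamma_h$, each written in its own harmonic coordinates. By \eqref{approx}, the difference of the metric coefficients solves a linear elliptic system with controlled coefficients and right hand side $O(w)$. It is $O(w)$ in $L^2$, and hence in every $C^j$. So $\Phi_B=\hat z^{-1}\circ z$ satisfies \eqref{smoothed} on a smaller ball.

On overlaps, $\Phi_{B'}^{-1}\Phi_B$ is $O(w)$-close to the identity in $C^0$ and preserves $\gamma_h$ up to $O(w)$ in every $C^j$. It is therefore harmonic up to $O(w)$, and so $O(w)$-close to the identity in every $C^j$. Gluing the maps $\Phi_B$ by the center of mass construction, over a cover of bounded multiplicity, gives $\Phi$. If a compact group acts, then $E$ is equivariant, and we replace $\Phi$ by the center of mass of its conjugates.

\smallskip
\emph{Step 3: the bound for $T(g)$.} Suppose that $T_i=T(g_i)\to\infty$. By Step 1 and the minimality of $T_i$, there are points $p_i=E(s_i,y_i)$ with $s_i\geq T_i$ and
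\begin{equation}\label{saturate}
\eps_i:=\abs{\cE}(p_i)=w_{T_i}(p_i).
\end{equation}
Lemma \ref{lem_hyp} gives $\eps_i\to0$, so $s_i-T_i\to\infty$. The models $\gamma_i=\gamma_{h_i}$, pointed at $(s_i,y_i)$, converge to the upper half-space model $(\HH^5,g_\HH)$, and $e^{s_i-r}$ converges to its height function $x$. By \eqref{smoothed}, a subsequence of $\eps_i^{-1}(\Phi_i^*g_i-\gamma_i)$ converges smoothly to a tensor $v$ on $\HH^5$ with $\abs{\D^jv}\leq C_jx^{5/2}$. Since $e^{-3s_i}=o(\eps_i)$, it follows from \eqref{approx} that $v$ solves the linearized Einstein equation.

We show that $v$ is a Lie derivative. Note that $\Lap x^{5/2}=-\frac{15}4x^{5/2}$. Using this function as a barrier on an exhaustion, we can solve
\[
\Lap\xi-4\xi=\diver v-\tfrac12\D\tr v,\qquad\abs{\D^j\xi}\leq C_jx^{5/2}.
\]
Then $v'=v-\cL_\xi g_\HH$ satisfies $\Lap v'+2v'-2(\tr v')g_\HH=0$, and hence
\begin{equation}\label{kato}
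\Lap\abs{v'}\geq-2\abs{v'}.
\end{equation}
For $0<\mu<4$ let $\varphi_\mu$ be the radial solution of $\Lap\varphi+\mu\varphi=0$ with $\varphi_\mu(0)=1$. It is positive and comparable to $e^{-(2-\sqrt{4-\mu})\rho}$. By \eqref{kato}, the mean of $\abs{v'}$ over a sphere $\partial B_\rho(p)$ is at least $\abs{v'}(p)\varphi_2(\rho)$. The mean of $x^{5/2}$ equals $x(p)^{5/2}\varphi_{15/4}(\rho)$, which decays faster. Therefore $v'=0$.

For a metric $g'$ let $\mathcal W(g')$ be its curvature tensor minus the curvature tensor of constant curvature $-1$ built from $g'$. The linearization of $\mathcal W$ at $g_\HH$ annihilates Lie derivatives. So near $(s_i,y_i)$ we have
\[
\mathcal W(\Phi_i^*g_i)=\mathcal W(\gamma_i)+o(\eps_i).
\]
Here $\mathcal W(\gamma_i)=o(1)$ and $\mathcal W(\gamma_i)(\cdot,\partial_r)\partial_r=0$. For $\abs{s-s_i}\leq1$, the curve $\Phi_i^{-1}E(s,y_i)$ lies within $O(\eps_i)$ of the $\gamma_i$-geodesic $(s,y_i)$ and has $\gamma_i$-acceleration $O(\eps_i)$. Its velocity is thus $\partial_r+O(\eps_i)$. Together these facts give $\abs{\cE}(p_i)=o(\eps_i)$, which contradicts \eqref{saturate}. So $T(g)$ is uniformly bounded, and \eqref{smoothed} gives \eqref{collar}.
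\end{proof}

We now return to the static vacua of Theorem \ref{thm_comp}. Let $\psi>0$ be the first eigenfunction in \eqref{positive} for the limit metric $k$. For large $i$, the metrics $h_i=\psi^2(d\theta^2+k_i)$ on $M=S^1\times N$ have scalar curvature at least $c>0$. We apply Lemma \ref{lem_collar} equivariantly for the group $\mathrm O(2)$ acting on $S^1$, so that $r$ and $\Phi$ descend to $Z_i$. We drop the index $i$ for the moment.

By \eqref{width}, the function $r$ is uniformly bounded below. Every point with $r\leq T+2$ has distance $T+2-r$ from $\Sigma_{T+2}$, and this hypersurface has bounded intrinsic diameter. Hence the \emph{core} $\{r\leq T+4\}\subset Z$ has uniformly bounded diameter.

In terms of the potential $f=-\log V$, the equations \eqref{static} read
\begin{equation}\label{quasi}
\Rc_q+\Hess_qf-df\otimes df=-4q,\qquad\Lap_qf-\abs{\D f}^2=-4.
\end{equation}
On $X$ we have $\Lap_gf=-4$ and $\Hess_gf(e,e)=-\abs{\D f}^2$, where $e=V^{-1}\partial_\theta$. So Bochner's formula gives
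\[
\tfrac12\Lap_g\abs{\D f}^2\geq\abs{\D f}^4-4\abs{\D f}^2.
\]
By \eqref{FG} we have $\abs{\D f}\to1$ at infinity, and the maximum principle yields
\begin{equation}\label{gradient}
\abs{\D f}\leq2.
\end{equation}
Since $f$ is bounded on $\Sigma_{T+2}$ by \eqref{C0}, it is uniformly bounded on the core.

As in \cite{HM15}, we pass to the conformal metric $\tilde q=e^{-f}q=Vq$. By \eqref{quasi}, the Hessian term cancels:
\begin{equation}\label{conformal}
\begin{split}
\widetilde{\Rc}&=\Rc_q+\Hess_qf+\tfrac12df\otimes df+\tfrac12\big(\Lap_qf-\abs{\D f}^2\big)q\\
&=\tfrac32df\otimes df-6e^f\tilde q.
\end{split}
\end{equation}
Thus on the core $\tilde q$ is uniformly equivalent to $q$ and has uniformly bounded Ricci curvature.

In the coordinates given by $\Phi$, we cut $Z$ at $r=T+3$, deform $\tilde q$ on $[T+2,T+3]\times N$ so that it becomes a product near the cut, and take the double. By \eqref{collar} and \eqref{conformal}, this produces closed $4$-manifolds with
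\begin{equation}\label{double}
\abs{\Rc}\leq C,\qquad\operatorname{diam}\leq C,\qquad\Vol\geq C^{-1}.
\end{equation}
By volume comparison they are uniformly noncollapsed. The estimate of Cheeger-Naber \cite{CN15} states that a $4$-manifold with $\abs{\Rc}\leq3$ and $\Vol B_1(p)\geq v>0$ satisfies $\int_{B_1(p)}\abs{\Rm}^2\leq C(v)$. Rescaling and covering by boundedly many balls, we obtain \eqref{toshow}.

With \eqref{double} and \eqref{toshow} in hand, Anderson's theorem \cite[Thm.~2.6]{And90} gives subconvergence to an orbifold with a continuous metric, in $C^{1,\alpha}$ away from finitely many points. By \eqref{collar}, none of these points lies in the collar. Away from them the convergence is smooth, by elliptic regularity in harmonic coordinates for \eqref{conformal} and the equation $\Lap_{\tilde q}f=-4e^f$. The estimates \eqref{collar} pass to the limit. Since $5/2>2$, they show that the limit is $C^2$ conformally compact and fills $k$.

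Finally, by Anderson-Cheeger \cite{AC91}, the doubles along a further subsequence are mutually diffeomorphic. Their diffeomorphisms are given by the convergence maps outside small neighborhoods of the finitely many points, so they respect the two halves. Hence every subsequence of the $\bar Z_i$ contains infinitely many diffeomorphic members, and only finitely many types occur. This proves Theorem \ref{thm_comp}.

\section{The proof of the existence theorem}\label{sec_exist}

We will join $k$ to a round metric, show that the fillings along this path form a compact space, and count them modulo two.

We begin with the path. If $\lambda(k)>0$, then also $\lambda_1(-8\Lap_k+R_k)>0$, so some $\Gamma$-invariant metric $e^{2\omega}k$ has positive scalar curvature. On the test function $e^{-s\omega/2}\chi$, the quadratic form of $-6\Lap+R$ for the metric $e^{2s\omega}k$ takes the value
\[
\int\Big(8\abs{\D\chi}^2+R_k\chi^2-2\big|\D\chi-\tfrac s2\chi\D\omega\big|^2\Big)\,dV_k .
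\]
This is concave in $s$, so $\lambda(e^{2s\omega}k)>0$ for all $s\in[0,1]$. By Marques \cite{Mar12} and Bamler-Kleiner \cite{BK19}, every metric of positive scalar curvature on $S^3/\Gamma$ can be joined through such metrics to one of constant curvature $1$. We identify the lift $k_0$ of the latter with the unit sphere. Then $\Gamma\subset\mathrm{SO}(4)$ acts linearly on $B^4$, and
\[
G=\mathrm O(2)\times\Gamma\quad\text{acts on}\quad X=S^1\times B^4,\qquad M=S^1\times S^3.
\]
\emph{From now on all tensors and maps are $G$-equivariant.} Note that an $\mathrm O(2)$-invariant metric on $X$ has the form \eqref{warped}.

Rescaling by first eigenfunctions, we obtain a continuous path of metrics $h_t$ of positive scalar curvature on $M$, with $h_0=d\theta^2+k_0$ and $h_1$ conformal to $d\theta^2+k$. After approximation by Bernstein polynomials, we may assume that $h_t$ is polynomial in $t$. It then has positive scalar curvature for $t$ in an open interval $I\supset[0,1]$.

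Let
\[
g_0=\cosh^2\!\rho\,d\theta^2+d\rho^2+\sinh^2\!\rho\,k_0
\]
be the hyperbolic metric on $X$. In the coordinate $r=\rho-\log2$ it equals $\gamma_{h_0}$. In this section $r$ denotes this fixed coordinate. Set $\bar g_t=g_0+\chi(r)(\gamma_{h_t}-\gamma_{h_0})$, where $\chi$ is a cutoff function that is supported far out and equals $1$ near infinity. Fix $\beta=9/4$. We write $C^\infty_\beta$ for the tensors that are $O(e^{-\beta r})$ together with all covariant derivatives, and $C^{j,\alpha}_\beta$, with $\alpha=1/8$, for the corresponding H\"older spaces. Define
\[
\cM=\{(t,g):t\in I,\ g-\bar g_t\in C^\infty_\beta,\ \Rc_g=-4g\},
\]
with the topology of $I\times C^\infty_\beta$. Let $\cD$ be the group of diffeomorphisms of $X$ that near infinity have the form $\exp\xi$ with $\xi\in C^\infty_\beta$, and let $\cS=\cM/\cD$. Since $\beta>2$, every element of $\cM$ is Poincar\'e-Einstein with boundary metric $h_t$. So it suffices to show that $\cS$ has a point over $t=1$.

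Let $E_g$ and $r_g$ be the geodesic coordinates of $(t,g)\in\cM$. We claim that
\begin{equation}\label{position}
d\big(E_g(s,y),(s,y)\big)\leq Ce^{-\beta s}\quad\text{for}\quad s\geq T,
\end{equation}
with $C$ and $T$ locally uniform on $\cM$. First, $r_g-r$ tends to zero at infinity and $\partial_r(r_g-r)\leq Ce^{-\beta r}$, so $r_g-r\geq-Ce^{-\beta r}$. Writing $E_g(s,y)=(a(s),y(s))$, we get $\int_s^\infty(1-\dot a)=a(s)-s\leq Ce^{-\beta s}$. The unit speed condition then gives $\int_s^\infty e^{2\sigma}\abs{\dot y}^2\,d\sigma\leq Ce^{-\beta s}$. By the Cauchy-Schwarz inequality, $E_g(s,y)=\exp_{(s,y)}\xi(s)$ with $\abs\xi=O(e^{-\beta s/2})$, where we use the exponential map of $\gamma_{h_t}$.

Put $\zeta=\abs\xi+\abs{\xi'}$. As long as $\zeta\leq1$, the geodesic equation gives $\abs{\xi''}\leq\abs\xi+C(e^{-\beta s}+\zeta^2)$. By interpolation $\zeta=O(e^{-\beta s/2})=o(e^{-s})$, so we can integrate from infinity to get
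\[
\zeta(s)\leq C\int_s^\infty e^{\sigma-s}\big(e^{-\beta\sigma}+\zeta(\sigma)^2\big)\,d\sigma .
\]
Here $C$ is locally uniform on $\cM$. This inequality first gives $\zeta=O(e^{-\beta s})$. A continuity argument from $s=\infty$ then gives \eqref{position} with uniform constants.

If $\phi\in\cD$, then $\phi\circ E_{\phi^*g}=E_g$ by the uniqueness of geodesic coordinates. Hence \eqref{position} bounds the displacement of $\phi$ by $Ce^{-\beta r}$, in terms of $g$ and $\phi^*g$ alone. Since isometries satisfy derivative bounds, the Arzel\`a-Ascoli theorem yields the following statement.
\begin{itemize}
\item[$(*)$] If $(t_i,g_i)\to(t,g)$ and $(t_i,\phi_i^*g_i)\to(t,g')$ in $\cM$, with $\phi_i\in\cD$, then $\phi_i$ subconverges to some $\phi\in\cD$ with $\phi^*g=g'$. If $g'=g$, then $\phi$ fixes the collar and so is the identity. In that case $\phi_i=\exp\xi_i$ with $\xi_i\to0$ in $C^\infty_1$.
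\end{itemize}
The projection $\cM\to\cS$ is open, so $(*)$ shows in particular that $\cS$ is Hausdorff.

\begin{lemma}[Properness]\label{lem_proper}
Every sequence $(t_i,g_i)\in\cM$ with $t_i\to t\in I$ subconverges in $\cS$.
\end{lemma}

\begin{proof}
The estimates of Section \ref{sec_comp} apply, and we first exclude bubbling. Suppose that the harmonic radius of $\tilde q_i$ on the core tends to zero, and rescale at points where it is smallest. By \eqref{double} and \eqref{toshow}, a subsequence converges to a complete nonflat Ricci-flat $4$-manifold with Euclidean volume growth and square integrable curvature. By Bando-Kasue-Nakajima \cite{BKN89} it is ALE. It is therefore diffeomorphic to the interior of a compact subdomain, and this subdomain embeds in $B^4$. So $S^4$ contains arbitrarily many disjoint copies of it. This contradicts a theorem of Chow-Freedman-Shin-Zhang \cite[Sec.~3]{CFSZ20}, by which a closed $4$-manifold contains only boundedly many disjoint copies of a given nonflat Ricci-flat ALE $4$-manifold.

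Hence a subsequence converges smoothly to a limit $(X_\infty,g_\infty)$ with an action of $G$, and the embeddings $\Phi_i$ of Lemma \ref{lem_collar} converge to an embedding $\Phi_\infty$. By the center of mass construction, there are equivariant diffeomorphisms $F_i:X_\infty\to X$ such that $F_i^*g_i\to g_\infty$ in $C^\infty_{\rm loc}$, and $F_i\circ\Phi_\infty=\Phi_i$ outside a fixed compact set. By \eqref{collar} and \eqref{position}, each $\Phi_i$ has the form $\exp\xi$ with $\xi\in C^\infty_\beta$ near infinity. So $\phi_i=F_i\circ F_1^{-1}$ lies in $\cD$. The metrics $\phi_i^*g_i$ converge locally smoothly, and since $\beta<5/2$, the bounds \eqref{collar} upgrade this to convergence in $\cM$.
\end{proof}

Call $(t,g)\in\cM$ \emph{nondegenerate} if every solution in $C^\infty_\beta$ of the linearized Einstein equation at $g$ has the form $\cL_\xi g$ with $\xi\in C^\infty_\beta$. This property is invariant under $\cD$.

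\begin{lemma}[Local structure]\label{lem_local}
Near any point $[t_*,g_*]$, the space $\cS$ is homeomorphic over $I$ to the zero set of a real analytic map $\Psi(t,a)\in\RR^d$, defined near $(t_*,0)\in\RR\times\RR^d$, for some $d\geq0$. The nondegenerate points are those where $\det D_a\Psi\neq0$.
\end{lemma}

\begin{proof}
We use the gauge of Graham-Lee \cite{GL91}. Let $\hat g_t=g_*+\bar g_t-\bar g_{t_*}$. For $g=\hat g_t+v$ set
\[
\tau=\tr_g(\D^g-\D^{\hat g_t}),\qquad\cF(t,v)=\Rc_g+4g-\tfrac12\cL_\tau g.
\]
The model $\gamma_{h_t}$ extends holomorphically to complex $t$ near $I$, and \eqref{approx} persists. So $\cF$ is a real analytic map from a neighborhood of $(t_*,0)$ in $I\times C^{2,\alpha}_\beta$ to $C^{0,\alpha}_\beta$.

Its derivative $D_v\cF(t_*,0)$ is $\frac12(\Lap_L+8)$, where $\Lap_L$ is the Lichnerowicz Laplacian of $g_*$, with leading term $\D^*\D$. By Lee \cite[Thm.~C, Prop.~D]{Lee06}, for weights in $(0,4)$ this operator is Fredholm of index zero, and its kernel is its $L^2$ kernel. By self-adjointness its range is the annihilator of this kernel. Averaging over $G$ shows that the index is zero on invariant tensors too. By the same theory and the maximum principle, the operator $\Lap-4$ on vector fields is an isomorphism for weights in $(0,5)$.

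Let $\cZ$ be the zero set of $\cF$ near $(t_*,0)$. By Schauder estimates, its elements lie in $I\times C^\infty_\beta$, and the two topologies agree on it. On $\cZ$ the Bianchi identity gives $\Lap\tau+\Rc(\tau)=0$. Since $\Rc<0$ and $\tau$ decays, we have $\tau=0$. So $\cZ$ consists of the nearby elements of $\cM$ for which the identity map $(X,g)\to(X,\hat g_t)$ is harmonic.

The linearization of the harmonic map equation at the identity map of $(X,g_*)$ is $\Lap-4$. By the implicit function theorem, for every $(t,g)\in\cM$ near $(t_*,g_*)$ there is a small $\xi\in C^\infty_\beta$ such that $\exp\xi:(X,g)\to(X,\hat g_t)$ is harmonic; compare \cite[Sec.~4]{CDLS05}. It depends continuously on $(t,g)$, and it is unique among vector fields that are small in $C^{2,\alpha}_1$. Existence and continuity show that the map $\cZ\to\cS$ is open. Uniqueness and $(*)$ show that it is injective near $(t_*,0)$.

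At a point of $\cZ$, the linearized Bianchi identity shows that $\ker D_v\cF$ consists of the solutions of the linearized Einstein equation with $D\tau(v)=0$. The operator $\xi\mapsto D\tau(\cL_\xi g)$ is a small perturbation of $\Lap-4$, and so it is an isomorphism. Hence $D_v\cF$ is invertible exactly at the nondegenerate points. The Lyapunov-Schmidt reduction of $\cF$ now gives $\Psi$.
\end{proof}

The next lemma is a version of the uniqueness of anti-de Sitter space, due to Wang \cite{Wan05} and Qing \cite{Qin04}. We include a short proof in the form that we need.

\begin{lemma}[The round cylinder]\label{lem_unique}
The only point of $\cS$ over $t=0$ is $[0,g_0]$, and it is nondegenerate.
\end{lemma}

\begin{proof}
Let $(0,g)\in\cM$. The $j$-fold cover of $(X,g)$ has as conformal infinity the product of $S^3$ with a circle of length $2\pi j$. Its Yamabe constant tends to $Y(S^4)$ as $j\to\infty$ \cite{Sch89}. By \eqref{LQS}, balls in the universal cover have the hyperbolic volume, so this cover is $\HH^5$. Thus $\cE=0$, and the Riccati equation gives $E_g^*g=\gamma_{h_0}=g_0$ near infinity. The lifted collar $[T,\infty)\times\RR\times S^3$ is connected, so the lift of $E_g$ extends to an isometry of the universal covers. It commutes with the deck transformations and the lifts of $G$, because it does so on the collar. It therefore descends to $X$, and the resulting map lies in $\cD$ by \eqref{position}.

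If $v\in\ker D_v\cF$ at $g_0$, then $\Lap\abs v\geq-2\abs v$ as in \eqref{kato}. On the other hand, $\varphi=\cosh^{-2}\!\rho$ satisfies $\Lap\varphi\leq-4\varphi$ on $(X,g_0)$, and $\abs v/\varphi\to0$ at infinity. So $v=0$ by the maximum principle.
\end{proof}

It remains to count. We use a parity argument from analytic bifurcation theory, compare Buffoni-Toland \cite{BT03}. Fix $t_*\in I$ and a point of $\cS$ over it. In the chart of Lemma \ref{lem_local}, the nondegenerate points with $t\neq t_*$ form a semianalytic set of dimension at most one, on which $t$ is a local coordinate. Near $(t_*,0)$ this set is a finite, possibly empty, disjoint union of half-branches that end at $(t_*,0)$. By Puiseux's theorem, each of them has the form $\{c(s):0<s<\eps\}$ for an injective analytic curve
\[
c(s)=(t_*\pm s^l,a(s)),\qquad\abs s<\eps .
\]
By analyticity we also have $\Psi(c(s))=0$ and $\det D_a\Psi(c(s))\neq0$ for small $s<0$. So $s<0$ describes a second half-branch, and the half-branches come in pairs.

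By Lemma \ref{lem_proper}, only finitely many points over $t_*$ carry half-branches, since such points cannot accumulate in any chart. By the same lemma, every nondegenerate point with $t\neq t_*$ close to $t_*$ lies on one of these half-branches. Since $\cS$ is Hausdorff, half-branches with different endpoints are disjoint for $t$ close to $t_*$. Hence the number of nondegenerate points over $t$ is finite for all $t\neq t_*$ near $t_*$, and it has the same parity on both sides of $t_*$.

This parity is a locally constant function of $t_*\in I$. It is odd at $t_*=0$, by Lemma \ref{lem_unique} and the implicit function theorem. So it is odd at $t_*=1$, and some point of $\cS$ lies over $t=1$. The group $\Gamma$ fixes the origin of $B^4$. This proves Theorem \ref{thm_exist}.

\begin{rem}
As in \cite{Lor26,MWYZ26}, the fixed point gives a bound for Yamabe constants. For every metric $k$ on $S^3/\Gamma$ we have
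\[
Y\big(S^1\times S^3/\Gamma,[d\theta^2+k]\big)\leq\abs\Gamma^{-1/2}\,Y(S^4).
\]
Indeed, we may assume that $\lambda(k)>0$. If $p$ is a fixed point of $\Gamma$ in the equivariant filling of the lifted metric, then $u_p$ descends to the quotient. By \eqref{volratio} it satisfies $\int u_p^4\leq\pi^2/(6\abs\Gamma)$ there, and testing \eqref{subsol} with $u_p$ gives the claim.
\end{rem}

\end{document}
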